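\documentclass[12pt]{amsart}

\usepackage{geometry}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\gal}{\operatorname{Gal}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\covol}{\operatorname{covol}}
\newcommand{\nr}{\mathrm{nr}}

\newcommand{\zz}{\mathbb{Z}}
\newcommand{\qq}{\mathbb{Q}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\ff}{\mathbb{F}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\xx}{\mathcal{X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{Upper Bounds for the Number of Mod $5$ Galois Representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

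\begin{abstract}
Let $N(X)$ count the irreducible representations $\gal(\overline{\qq}/\qq)\to\GL_2(\ff_5)$ with cyclotomic determinant and conductor at most $X$. The heuristics of Malle and Bhargava predict that $N(X)=X^{1+o(1)}$, and Serre's modularity conjecture, now a theorem, gives $N(X)\ll X^2$. We prove that $N(X)\ll X^{\frac{31}{20}+\epsilon}$. The proof attaches a small binary sextic to each representation, and then sieves these sextics by means of Hitchin's correspondence between sextics and pairs of icosahedra.
\end{abstract}
\maketitle

\section{Introduction and Statement of Results}

Write $\chi$ for the mod $5$ cyclotomic character, and $N(X)$ for the number of isomorphism classes of continuous irreducible representations
\[\rho\colon\gal(\overline{\qq}/\qq)\to\GL_2(\ff_5),\qquad\det\rho=\chi,\]
whose prime-to-$5$ Artin conductor is at most $X$. The groups $\GL_2(\ff_2)$ and $\GL_2(\ff_3)$ are solvable, so $\ff_5$ is the first prime field over which such a count cannot be reduced to class field theory. The heuristics of Malle \cite{Malle} and Bhargava \cite{Bhargava-Mass}, which Lipnowski \cite{Lipnowski} has examined for the groups $\GL_2(\ff_p)$, suggest that
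\[N(X)\buildrel{?}\over{=}X^{1+o(1)}.\]

Two known theorems give upper bounds. The quintic algebra attached to $\rho$ through $\PGL_2(\ff_5)\simeq S_5$ has discriminant $O(X^4)$, so Bhargava's count of quintic fields \cite{Bhargava-Quint} leads to the exponent $4$. On the other hand, Khare and Wintenberger \cite{KW} proved Serre's conjecture, by which $\rho$ comes from a cusp form of bounded weight on some $\Gamma_0(N)$ with $N\leq X$. Adding up dimensions gives
\[N(X)\ll X^2.\]
Alberts \cite{Alberts} has recently developed this second argument systematically for projective representations over finite fields. As far as we know, it is the best bound for $N(X)$ to date. It makes no use of the fact that the Hecke eigenvalues lie in $\ff_5$ and not merely in $\overline{\ff}_5$. We show that this restriction saves a power of $X$.

\begin{thm}\label{mainthm}
For every $\epsilon>0$,
\[N(X)\ll X^{\frac{31}{20}+\epsilon}.\]
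\end{thm}

\begin{rem}
Constants implied by $\ll$, $\asymp$ and $O(\cdot)$ depend at most on $\epsilon$, whose value may change from line to line.
\end{rem}

The same bound follows for the number of $\ff_5$-valued systems of Hecke eigenvalues, taken up to finitely many primes, that occur in cusp forms of any weight on $\Gamma_0(N)$ with $N\leq X$. Indeed, a twist by a power of $\chi$ makes the determinant equal to $\chi$, and only $O(X^{1/2+\epsilon})$ of the systems are reducible.

Theorem~\ref{mainthm} falls short of the predicted exponent $1$, which remains open. As in Schmidt's bound for number fields \cite{Schmidt}, we use Minkowski's theorem to attach a short vector to each object being counted. Here the vector is a binary sextic, and by work of Hitchin \cite{Hitchin} it lifts to a double cover of the space of sextics. We count such sextics by a form of Heath-Brown's square sieve \cite{HB}, in which the Fourier transform can be computed exactly and is supported on a hypersurface. The representations for which this fails come from elliptic curves of small conductor, and a bound of Duke and Kowalski \cite{DK} disposes of them.

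\section{Icosahedra and Binary Sextics \label{sec:geometry}}

Let $V_d$ be the representation of $\SL_2$ on forms of degree $d$ in $s$ and $t$, and put $V=V_6$. In the basis $f_i=s^{6-i}t^i$, the invariant symmetric pairing on $V$ is given by $\langle f_i,f_{6-i}\rangle=(-1)^i\binom6i^{-1}$, all other products being zero.

Following Klein, we identify $\pp^1=\pp(V_1)$ with the modular curve $X(5)$ attached to $\zz/5\times\mu_5$. Its cusps are the zeros of $\Phi=st(s^{10}+11s^5t^5-t^{10})$, and in the coordinate $\tau=s/t$,
\begin{equation}\label{jmap}
j=-\frac{(\tau^{20}-228\tau^{15}+494\tau^{10}+228\tau^5+1)^3}{\tau^5(\tau^{10}+11\tau^5-1)^5}.
\end{equation}
The stabilizer of $x_0=[\Phi]\in\pp(V_{12})$ is the binary icosahedral group $\Gamma\subset\SL_2(\qq(\zeta_5))$, which is Galois stable and lies in $\SU(2)$.

\begin{defi}
An \emph{icosahedron} is a point of the orbit $\xx=\SL_2\cdot x_0$. Its \emph{axes} are the six quadratic forms, up to scaling, that vanish at a pair of opposite vertices.
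\end{defi}

Under $\Gamma$, the space $V$ is the orthogonal sum of the irreducible representations
\begin{equation}\label{bases}
U=\operatorname{span}(f_3,\ f_0+3f_5,\ f_6-3f_1),\qquad K=\operatorname{span}(f_2,\ f_4,\ f_0-2f_5,\ f_6+2f_1).
\end{equation}
Here $U$ is spanned by the cubes of the axes, and is the twist of $V_2$ by the outer automorphism of $\Gamma/\pm1\simeq A_5$. Let $Z\subset\pp(U)$ be the conic $\langle u,u\rangle=0$. The unique $\Gamma$-equivariant cubic map $\pp(U)\dashrightarrow\pp(K)$ is defined over $\qq$, and takes $Z$ isomorphically onto a curve $Z'$ of degree $6$. For $x=gx_0$, we write $U_x$, $K_x$, $Z_x$, $Z'_x$ for the translates by $g$. They are defined over $\qq$ if $x$ is.

\begin{thm}[Hitchin {\cite[\S\S4--8]{Hitchin}}]\label{hitchin}
A general $\ell\in V$ lies in $K_x$ for exactly two $x\in\xx$. If a nonzero $\ell\in K$ lies in $K_x$ for infinitely many $x$, then $[\ell]$ lies on $Z'$ or on one of six disjoint lines, which correspond to the six axes.
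\end{thm}

By an \emph{invariant} we mean a nonzero homogeneous $\SL_2$-invariant polynomial on $V$ with integer coefficients. A general sextic is stable, so every proper closed $\SL_2$-stable cone in $V$ lies in the zero set of an invariant.

\begin{lm}\label{geometry}
There are invariants $F$ and $G$ for which the following hold.
\begin{enumerate}
\item The cover $\{(x,\ell):\ell\in K_x\}\to V$ is finite \'etale of degree $2$ over $F\neq0$. If $F(\ell)\neq0$, then the cubic curve $\langle q^3,\ell\rangle=0$ in $\pp(V_2)$ is smooth.
\item The fibers of this cover have dimension at most $1$ over $\ell\neq0$, and are finite outside a closed subset of dimension at most $4$.
\item $G$ vanishes on every $U_x$. A sextic that is not a multiple of a cube lies in only finitely many $U_x$.
\item For $q\neq0$, we have $q^3\in U_x$ if and only if $q$ is an axis of $x$.
\end{enumerate}
\end{lm}

\begin{proof}
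Part (1) follows from Theorem~\ref{hitchin}, since the cubic is smooth for $\ell=f_0+f_3+f_6$.

At $x_0$, the tangent space to the fiber over $\ell\in K$ is the kernel of the map $\mathfrak{sl}_2\to V/K$ given by $\xi\mapsto\xi\ell$. If $k_1,\ldots,k_4$ are the coordinates of $\ell$ in the basis \eqref{bases}, the determinant of this map is a nonzero multiple of
\[k_1k_2^2+k_3^2k_4-5k_1^2k_3-5k_2k_4^2.\]
This cubic is nonsingular, so the rank is at least $2$ when $\ell\neq0$. By Theorem~\ref{hitchin}, the infinite fibers lie in a variety of dimension $5$. This proves (2).

The union of the $U_x$ has dimension at most $6$, which gives $G$. If $h$ lies in infinitely many $U_x$, then after a translation we have $h\in U$ and $\xi h\in U$ for some $\xi\neq0$. As a representation of $A_5$, the space $\mathfrak{sl}_2\otimes U$ is the sum of irreducibles of dimensions $4$ and $5$, so $\xi U\subset K$. Thus $\xi h=0$, and $h$ is a multiple of the cube of the quadratic form killed by $\xi$. This proves (3).

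Finally, if $q=q_0s^2+q_1st+q_2t^2$, then $q^3\in U$ means that
\[q_0(q_0q_2+q_1^2)=q_2(q_0q_2+q_1^2)=0,\qquad q_1q_2^2=q_0^3,\qquad q_1q_0^2=-q_2^3.\]
These equations have exactly six projective solutions, which must be the axes.
\end{proof}

We now fix a finite set of primes $S\supset\{2,3,5\}$ with the following properties. The objects above, and the decompositions of the $\bigwedge^jV$ into copies of the $V_d$, have good reduction outside $S$; and Lemma~\ref{geometry} holds over $\zz[1/S]$. The finite fibers in that lemma have $O(1)$ points.

\section{Upper Bounds via Lattice Point Counting \label{sec:lattice}}

Let $\rho$ be irreducible with determinant $\chi$. An isomorphism $\bigwedge^2\rho\simeq\mu_5$ determines a twist $X_\rho$ of $X(5)$, whose noncuspidal rational points give elliptic curves $E$ with $E[5]\simeq\rho$. Shepherd-Barron and Taylor \cite[\S1]{SBT} showed that $X_\rho\simeq\pp^1$ over $\qq$. Its cusps therefore form an icosahedron $x\in\xx(\qq)$, well defined up to $\PGL_2(\qq)$. If $x=gx_0$, then $\sigma\mapsto g^{-1}\sigma(g)\in\Gamma/\pm1$ is the cocycle defining $X_\rho$.

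The Galois group permutes the axes of $x$ as it permutes the lines in $\rho$. Hence $x$ has no rational axis or vertex, and $x$ determines the projective representation $\pp\rho$ up to $O(1)$ choices. Multiplying the isomorphism $\bigwedge^2\rho\simeq\mu_5$ by $2$ changes the cocycle by the outer automorphism. This gives a second twist $X'_\rho$, and the description of $U$ above shows that $X'_\rho\simeq Z_x$.

For $p\notin S$, inertia at $p$ acts tamely with determinant $1$, so its projective image is cyclic of order $e_p\in\{1,2,3,5\}$. For $\delta\in\qq$, let $d_p(\delta)\in\SL_2(\overline{\qq}_p)$ be the diagonal matrix that multiplies $s$ by $p^{\delta/2}$.

\begin{lm}\label{normal}
For $p\notin S$ there are numbers $\delta_p\in\{0,\frac15,\frac25,\frac13,\frac12\}$, with denominator $e_p$, such that after a change of coordinates in $\PGL_2(\qq)$ we can write $x=g_px_0$ with $g_p\in\SL_2(\overline{\qq}_p)$ as follows.
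\begin{enumerate}
\item If $p\notin S$, then $g_p\in\SL_2(\zz_p)\,d_p(\delta_p)\SL_2(\overline{\zz}_p)$. If also $\delta_p\neq\frac15$, then $g_p\in d_p(\delta_p)\SL_2(\overline{\zz}_p)$.
\item If $p\notin S$ and $e_p=5$, then $g_p\in\SL_2(\zz_p^{\nr})\,d_p(\delta_p)$.
\item If $p\in S$, then $g_p$ lies in a fixed finite union of cosets $\SL_2(\zz_p)g$.
\end{enumerate}
Replacing $X_\rho$ by $X'_\rho$ interchanges the values $\frac15$ and $\frac25$.
\end{lm}

\begin{proof}
Let $p\notin S$ and $x=gx_0$. The norm $\|g^{-1}\cdot\|_p$ on $V_1$ gives a Galois-fixed point in the Bruhat--Tits tree of a tame extension of $\qq_p$. By tame descent \cite{Prasad}, this point lies in the tree of $\qq_p$. Let $\delta_p\leq\frac12$ be its distance from a nearest vertex. Inertia acts on the reduction of $\pp^1$ at this point through $\sigma\mapsto\sigma(p^{\delta_p})/p^{\delta_p}$. Since $\Gamma/\pm1$ injects under reduction, $\delta_p$ has denominator $e_p$. For $p\in S$, the group $\PGL_2(\qq_p)$ has finitely many orbits on $\xx(\qq_p)$, by the finiteness of local Galois cohomology.

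Choose a lattice in $V_1(\qq)$ that gives a nearest vertex at each $p\notin S$, and that puts $x$ into one of finitely many standard positions at each $p\in S$. A basis of this lattice gives (3) and the first half of (1). The second half follows because $\SL_2(\zz)$ surjects onto every $\SL_2(\zz/n)$, and $d_p(\delta_p)^{-1}\kappa\,d_p(\delta_p)$ is integral when $\kappa\equiv1\bmod p$.

Suppose that $e_p=5$. Multiplying $g$ on the right by an element of $\Gamma$, we may assume that on inertia the cocycle is that of $d_p(\delta)$, with $\delta\in\{\frac15,\frac25\}$. Then $g\,d_p(\delta)^{-1}\in\PGL_2(\qq_p^{\nr})$. It follows that $\delta=\delta_p$ and that this element fixes the standard vertex, which gives (2). The last assertion holds because the outer automorphism interchanges the two classes of elements of order $5$.
\end{proof}

Let $a$, $b$ and $c$ be the products of the primes $p\notin S$ with $\delta_p=\frac15$, with $\delta_p=\frac25$, and with $\delta_p\in\{\frac13,\frac12\}$, respectively. Then $abc^2$ depends only on $\pp\rho$, and divides the conductor of $\rho$.

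On each $V_d$ and $\bigwedge^jV$, let $\|\cdot\|_p$ be the maximum of the absolute values of the coefficients, and let $\|\cdot\|_\infty$ be an $\SU(2)$-invariant Hermitian norm. Write $x=g_\infty x_0$ at the infinite place as well. For a nonzero rational vector $w$, put
\[\|w\|_{x,v}=\|g_v^{-1}w\|_v\qquad\text{and}\qquad H_x(w)=\prod_v\|w\|_{x,v}.\]
If $x=gx_0$ over $\overline{\qq}$, then all conjugates of $g$ lie in $g\Gamma$. So $H_x(w)$ agrees, up to a bounded factor, with the absolute Weil height of $[g^{-1}w]$.

\begin{defi}
We call $\rho$ \emph{exceptional} if $\pp\rho\simeq\pp E[5]$ for an elliptic curve $E/\qq$ of conductor at most $(abc^2)^{31/20}$.
\end{defi}

\begin{lm}\label{heights}
Suppose that $\rho$ is not exceptional. Then all nonzero $y\in V_1(\qq)$, and all nonzero $u\in U_x(\qq)$ with $\langle u,u\rangle=0$, satisfy
\[H_x(y)^{60}\gg ab^2(abc^2)^{11/4}\qquad\text{and}\qquad H_x(u)^{30}\gg a^2b\,(abc^2)^{11/4}.\]
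\end{lm}

\begin{proof}
The point $[y]\in X_\rho(\qq)$ is not a cusp. It gives a curve $E$ with $E[5]\simeq\rho$, and $j(E)$ has height $\asymp H_x(y)^{60}$. If $p\mid ab$, then by Lemma~\ref{normal}(2) the coordinate $\tau$ of $g_p^{-1}y$ has valuation in $\pm\delta_p+\zz$, so \eqref{jmap} gives $\ord_pj(E)\leq-5\delta_p$. Let $n$ be the product of the other primes outside $S$ at which $j(E)$ is not integral. At these primes $e_p\neq5$, so $5\mid\ord_pj(E)$ by the theory of the Tate curve. Hence $ab^2n^5\ll H_x(y)^{60}$.

Some quadratic twist of $E$ has multiplicative reduction at the primes dividing $abn$, and good reduction at the primes outside $S$ that do not divide $abcn$. Its conductor is $O(abc^2n)$, so $n\gg(abc^2)^{11/20}$. This proves the first bound. For the second, apply the same reasoning to the point $[u]$ of $Z_x\simeq X'_\rho$. Now $a$ and $b$ are interchanged, and the $j$-invariant has height $\asymp H_x(u)^{30}$ because $Z$ is a conic.
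\end{proof}

Fix $b$, $c$, the numbers $\delta_p$ for $p\mid c$, and a number $A\geq1$. Put
\[T=Abc^2\qquad\text{and}\qquad Q=\frac{T^{31/20}}{(bc)^2}=A^{\frac{31}{20}}b^{-\frac9{20}}c^{\frac{11}{10}}.\]
By Hermite's theorem, we may assume that $T$ exceeds any given constant. Let $\mathcal S$ be the set of all icosahedra, normalized as in Lemma~\ref{normal}, that come from nonexceptional representations with these data and with $A/2<a\leq A$.

Since $x\in\mathcal S$ is real and $\Gamma\subset\SU(2)$, we have $g_\infty\in\SL_2(\rr)\SU(2)$. Thus $x$ determines a point of $\hh=\SL_2(\rr)/\operatorname{SO}(2)$. We say that $x$ is \emph{near} $z\in\hh$ if this point is within distance $1$ of $z$, and we let $M(z)$ be the number of $x\in\mathcal S$ near $z$. Let $\Gamma_0(bc)\subset\SL_2(\zz)$ be the stabilizer of the norms $\|d_p(\delta_p)^{-1}\cdot\|_p$ for $p\mid bc$. It acts on $\mathcal S$ with stabilizers of order at most $120$. Averaging over $z$, in the manner of \cite{Bhargava-Quint}, gives
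\begin{equation}\label{average}
\#\big(\Gamma_0(bc)\backslash\mathcal S\big)\ll\int_{\Gamma_0(bc)\backslash\hh}M(z)\,dz,
\end{equation}
where $dz$ is hyperbolic measure. The domain of integration has volume $O((bc)^{1+\epsilon})$.

For $z=g_z\operatorname{SO}(2)$, put $|w|=\|g_z^{-1}w\|_\infty$. Put $\|w\|_{z,p}=\|d_p(\delta_p)^{-1}w\|_p$ if $p\mid bc$, and $\|w\|_{z,p}=\|w\|_p$ otherwise. Let $H_z(w)$ be the product of all these norms. If $x$ is near $z$, the norms attached to $x$ and to $z$ are comparable at $S\cup\{\infty\}$, and equal at every other prime not dividing $a$. Consider the lattice
\[\Lambda=\{\ell\in V(\qq):\ \|\ell\|_{z,p}\leq p^{3/5}\text{ for }p\mid b,\quad\|\ell\|_{z,p}\leq1\text{ for }p\nmid b\},\]
which does not depend on $x$ or $z$. Let $L_x$ be its projection to $U_x$ along $K_x$.

\begin{lm}\label{table}
Let $x\in\mathcal S$ and $p\notin S$. Over $\zz_p^{\nr}$, the lattices $\Lambda\cap K_x$ and $L_x$ have orthogonal bases for $\|\cdot\|_{x,p}$, whose norms are the powers of $p$ with the following exponents.
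\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c}
\delta_p&\Lambda\cap K_x&L_x\\\hline
0&(0,0,0,0)&(0,0,0)\\
1/5&\frac15(1,-1,-2,-3)&\frac15(3,2,0)\\
2/5&\frac15(3,2,1,-1)&\frac15(1,0,-1)\\
1/3&\frac13(0,0,-1,-2)&\frac13(0,-1,-2)\\
1/2&\frac12(0,0,-1,-1)&\frac12(0,-1,-1)
\end{array}
\]
If $x$ is near $z$, then $\covol(\Lambda\cap K_x)\asymp Ac/b$ and $\covol(L_x)\asymp c/A$ with respect to $|\cdot|$.
\end{lm}

\begin{proof}
Suppose that $\delta_p=\frac15$. Then $\Lambda\otimes\zz_p=V(\zz_p)$, and by Lemma~\ref{normal}(2) we may take $g_p=d_p(\frac15)$. By \eqref{bases}, the lattices $\Lambda\cap K_x$ and $\Lambda\cap U_x$ have the bases
\[(f_2,\ f_4,\ pf_0-2f_5,\ f_6+2pf_1)\qquad\text{and}\qquad(f_3,\ pf_0+3f_5,\ f_6-3pf_1).\]
Since $\|f_i\|_{x,p}=p^{(3-i)/5}$ and $L_x$ is dual to $\Lambda\cap U_x$ at $p$, this gives the stated exponents.

In the other cases $\Lambda\otimes\zz_p$ is a ball for $\|\cdot\|_{x,p}$, and $U_x\oplus K_x$ is orthogonal for this norm. So it is enough to find the exponents modulo $\zz$. For $\delta_p=\frac25$, they are read off from \eqref{bases} as before. In general, an orthogonal basis over $\qq_p^{\nr}$ is given by vectors $p^\alpha g_pw$, where $w$ runs over unit eigenvectors of the image of inertia in $\Gamma/\pm1$, and the eigenvalue determines $\alpha$ modulo $\zz$. An element of order $3$ has eigenvalues $(1,1,\zeta_3,\zeta_3^2)$ on $K$ and $(1,\zeta_3,\zeta_3^2)$ on $U$. An element of order $2$ has eigenvalues $(1,1,-1,-1)$ and $(1,-1,-1)$. This gives the remaining rows.

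If $\omega$ generates the top exterior power of either lattice, then $[g^{-1}\omega]$ is independent of $x$. Thus $H_x(\omega)\asymp1$, and the table determines the covolume $|\omega|$.
\end{proof}

By Minkowski's theorem, there is a number
\[R\asymp(Ac/b)^{1/4}\]
such that $\Lambda\cap K_x$ contains a nonzero $\ell$ with $|\ell|\leq R$ whenever $x\in\mathcal S$ is near $z$. The next lemma shows that, in order to bound $M(z)$, we need only count these sextics.

\begin{lm}\label{multiplicity}
A nonzero $\ell\in\Lambda$ with $|\ell|\leq R$ lies in $K_x$ for only $O(1)$ of the $x\in\mathcal S$ near $z$.
\end{lm}

\begin{proof}
Let $x$ be one of them. It has no rational axis, so $[\ell]$ lies on none of the six lines of Theorem~\ref{hitchin}. If $[\ell]$ lies on $Z'_x$, then it is the image of a point $[u]\in Z_x(\qq)$, and $H_x(\ell)\asymp H_x(u)^3$. By Lemma~\ref{table},
\[H_x(u)^{30}\ll\big(R\,A^{1/5}b^{3/5}\big)^{10}\ll A^2b\,T^{5/2}.\]
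For large $T$ this contradicts Lemma~\ref{heights}. So the fiber over $\ell$ is finite.
\end{proof}

\section{Proof of Theorem~\ref{mainthm} when $a$ and $b$ are Balanced \label{sec:balanced}}

When neither of $a$ and $b$ is much larger than the other, a pigeonhole argument is enough.

\begin{lm}\label{balanced}
If $A/2\leq b\leq(Ac)^2$, then $M(z)\ll Q$ for all $z$.
\end{lm}

\begin{proof}
Among the $x\in\mathcal S$ near $z$, choose one for which the length $\lambda\leq R$ of a shortest nonzero vector of $\Lambda\cap K_x$ is greatest. The vectors of $\Lambda$ of length at most $\lambda/3$ have distinct projections to $L_x$. So Lemma~\ref{multiplicity} gives
\[M(z)\ll\#\{\ell\in\Lambda:|\ell|\leq\lambda\}\ll\#\{\ell\in\Lambda:|\ell|\leq\lambda/3\}\ll\#\{u\in L_x:|u|\leq R\}.\]
Let $\mu_1$ and $\mu_1^*$ be the first minima of $L_x$ and of its dual, and put $\Omega=R^3/\covol(L_x)$. By Minkowski's second theorem and Mahler's duality for successive minima,
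\[M(z)\ll1+\frac R{\mu_1}+\frac{\Omega}{R\mu_1^*}+\Omega.\]
Our hypothesis gives $Q\geq1$ and $\Omega/Q\asymp A^{1/5}b^{-3/10}c^{-27/20}\ll1$. It remains to treat the two middle terms.

Let $u$ be a shortest nonzero vector of $L_x$. Since $|\langle u,u\rangle|_p\leq\|u\|_{x,p}^2$ for $p\notin S$, Lemma~\ref{table} shows that $a\langle u,u\rangle$ has bounded denominator. So $\mu_1\gg A^{-1/2}$ unless $\langle u,u\rangle=0$. In that case $H_x(u)\gg T^{1/12}$ by Lemma~\ref{heights}, and hence $\mu_1\gg T^{1/12}A^{-3/5}b^{-1/5}$. Therefore
\[\frac{R}{\mu_1Q}\ll A^{-\frac45}b^{\frac15}c^{-\frac{17}{20}}+A^{-\frac{47}{60}}b^{\frac{19}{60}}c^{-\frac{61}{60}}\ll1.\]
For the dual lattice, the exponents in Lemma~\ref{table} change sign. The same argument gives $\mu_1^*\gg c^{-1/2}$ or $\mu_1^*\gg T^{1/12}b^{-1/5}c^{-2/3}$, and so
\[\frac{\Omega}{R\mu_1^*Q}\ll A^{-\frac1{20}}b^{-\frac1{20}}c^{-\frac{11}{10}}+A^{-\frac2{15}}b^{\frac1{15}}c^{-\frac{11}{10}}\ll1.\qedhere\]
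\end{proof}

\section{Proof of Theorem~\ref{mainthm} when $a$ is Large \label{sec:large}}

We now assume that $D=A/(bc)^2\geq1$. The argument of Section~\ref{sec:balanced} is too weak here: when $b=c=1$, there are at least of order $A^{7/4}$ sextics of length at most $R$. We will first control the shape of $\Lambda$, and then sieve for the sextics that lie in $K_x$ for some rational $x$.

\begin{defi}
The \emph{depth} $Y(z)$ of $z\in\hh$ is the least $Y\geq1$ such that $H_z(y)\geq1/Y$ for all nonzero $y\in V_1(\qq)$.
\end{defi}

\begin{lm}\label{depth}
If $M(z)\neq0$, then $Y(z)\ll D^{3/80}$. For $Y\geq1$, the points of $\Gamma_0(bc)\backslash\hh$ of depth at least $Y$ have measure $O((bc)^{1+\epsilon}Y^{-2})$.
\end{lm}

\begin{proof}
If $x$ is near $z$, then $H_x(y)\ll A^{1/10}H_z(y)$. So Lemma~\ref{heights} gives
\[H_z(y)^{-60}\ll A^5b^{-2}T^{-11/4}\leq D^{9/4}.\]
For the second claim we may take $Y>1$. The primitive vectors $y\in V_1(\zz)$ fall into $O((bc)^\epsilon)$ orbits under $\Gamma_0(bc)$, one for each cusp. At $p\mid bc$, we have $\|y\|_{z,p}=p^{\delta_p/2}$ if $p$ divides the width of the cusp, and $\|y\|_{z,p}=p^{-\delta_p/2}$ if not. Modulo the stabilizer of $y$, the set of $z$ with $|y|\leq r$ has measure $O(r^2)$ times the width. So each cusp contributes $\ll Y^{-2}\prod_{p\mid bc}\max(p^{1-\delta_p},p^{\delta_p})\leq bc\,Y^{-2}$.
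\end{proof}

Fix $z$ with $M(z)\neq0$, and write $Y=Y(z)$. If a lattice has successive minima $\lambda_1\leq\cdots\leq\lambda_7$, we call the numbers $r/\lambda_i$ the \emph{sides} of its ball of radius $r$. Let $n_1\geq\cdots\geq n_7$ be the sides of the ball of radius $R$ in $\Lambda$. Put
\[(\beta_i)=\tfrac15(3,2,1,1,0,-1,-1),\qquad(\gamma_i)=\tfrac13(0,0,0,-1,-1,-2,-2),\]
\[\nu_i=R\,Y^{8-2i}b^{\beta_i}c^{\gamma_i},\qquad\Pi_j=\nu_1\cdots\nu_j.\]

\begin{lm}\label{sides}
For $0\leq j\leq7$, we have $n_1\cdots n_j\ll\Pi_j$.
\end{lm}

\begin{proof}
By Gauss's lemma, $H_z$ is multiplicative on binary forms of bounded degree, up to a bounded factor. A form of degree at least $2$ that is irreducible over $\qq$ has nonzero discriminant, so it has $H_z\gg1$ by the product formula. Hence $H_z\gg Y^{-d}$ on $V_d(\qq)\setminus\{0\}$. Since $\bigwedge^jV$ is a sum of representations $V_d$ with $d\leq j(7-j)$, its nonzero rational vectors satisfy $H_z\gg Y^{-j(7-j)}$.

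Apply this to the wedge $\omega$ of independent vectors attaining the first $j$ minima of $\Lambda$. Lemma~\ref{table} shows that $\|\omega\|_{z,p}$ is at most $p^{\beta_1+\cdots+\beta_j}$ for $p\mid b$, and at most $p^{\gamma_1+\cdots+\gamma_j}$ for $p\mid c$. It is at most $1$ at all other primes. Since $|\omega|\ll\lambda_1\cdots\lambda_j$, the lemma follows.
\end{proof}

We will sieve with primes of size
\[P=(A/bc)^{1/4}Y^{-2}.\]
The $\nu_i$ are nonincreasing, and Lemma~\ref{depth} gives $\nu_7\gg D^{1/4}Y^{-6}\gg1$. From the definitions,
\begin{equation}\label{Pbounds}
1\ll\nu_7\ll P\ll\nu_5,\qquad P^3\ll\nu_4\nu_5\nu_6\nu_7,\qquad P^5\ll\nu_3\nu_4\nu_5\nu_6\nu_7.
\end{equation}
The minima of $\Lambda$ and of its dual $\Lambda^*$ lie between $T^{-O(1)}$ and $T^{O(1)}$. So in a reduced basis of either lattice, a fixed invariant has coefficients of height $T^{O(1)}$. In particular, its nonzero values on lattice vectors of length $T^{O(1)}$ involve $O(\log T)$ primes.

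\begin{lm}\label{growth}
Take a ball of radius $T^{O(1)}$ in $\Lambda$ or $\Lambda^*$, with sides $k_1\geq\cdots\geq k_7$. Then $F$ and $G$ have $\ll T^\epsilon\prod_{i\leq5}(1+k_i)$ zeros in it.
\end{lm}

\begin{proof}
In a reduced basis, the ball is covered by $O(\prod_{i\leq5}(1+k_i)/k^5)$ cubes of side $k=1+k_5$. So it suffices to show that each irreducible factor of $FG$ has $O(T^\epsilon k^5)$ zeros in each cube.

Such a factor is an invariant, so its degree is $2$ or at least $4$. As $V$ is irreducible, it is not a polynomial in two linear forms. The affine dimension growth theorem \cite{Salberger, Vermeulen} says that an irreducible integer polynomial of degree $d\geq4$ in $n$ variables, which is not a polynomial in two linear forms, has $O_{d,n,\epsilon}(k^{n-2+\epsilon})$ integer zeros in a cube of side $k$, uniformly in its coefficients.

This leaves the nondegenerate quadratic form $\langle\ell,\ell\rangle$. After a bounded change of basis, it is nondegenerate in the first two variables. Fixing the other five and completing the square gives an equation $y_1^2-\Delta y_2^2=n$, where $\Delta\neq0$ and $n$ is a nonzero polynomial in those five variables. There are $O(T^\epsilon)$ solutions in the cube when $n\neq0$, by the divisor bound, and $O(k)$ solutions for each of the $O(k^4)$ choices with $n=0$.
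\end{proof}

For $p\notin S$ and $\ell,h\in V(\ff_p)$, let $r_p(\ell)$ be the number of $x\in\xx(\ff_p)$ with $\ell\in K_x$, and let $r_p^*(h)$ be the number with $h\in U_x$. Put $\phi_p(h)=0$ if $h$ is a multiple of a cube, and $\phi_p(h)=r_p^*(h)$ otherwise. By Lemma~\ref{geometry}(3), $\phi_p$ is bounded and is supported on $G=0$. Our sieve weight is the real function
\[\psi_p(\ell)=p^{-3}\sum_{h\in V(\ff_p)}\phi_p(h)\,e^{2\pi i\langle h,\ell\rangle/p}.\]

\begin{lm}\label{fourier}
We have $\psi_p(0)\ll p^3$, and $\psi_p(\ell)=r_p(\ell)+O(1)$ for $\ell\neq0$. If $F(\ell)\neq0$, then
\[\psi_p(\ell)=r_p(\ell)-1+O(p^{-1/2}).\]
\end{lm}

\begin{proof}
Since $K_x=U_x^\perp$, using $r_p^*$ in place of $\phi_p$ would give exactly $r_p(\ell)$. We evaluate the omitted terms. By Lang's theorem, $r_p^*(0)=\#\xx(\ff_p)=p^3-p$. By Lemma~\ref{geometry}(4), $r_p^*(q^3)=0$ if $q\neq0$ is degenerate. If $q$ is nondegenerate, the icosahedra with axis $q$ form one geometric orbit of the torus fixing $q$, so $r_p^*(q^3)=p\pm1$.

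Suppose that $\eta$ of the $p^2$ nondegenerate points $[q]\in\pp(V_2)(\ff_p)$ satisfy $\langle q^3,\ell\rangle=0$. If $\ell\neq0$, then $\eta\ll p$ because cubes span $V$. Summing over the nonzero multiples of each $q^3$, we find
\[\psi_p(\ell)=r_p(\ell)-\frac{p^3-p}{p^3}-\frac{p^2\eta-p^3+O(p^2)}{p^3}=r_p(\ell)-\frac\eta p+O(p^{-1}).\]
If $F(\ell)\neq0$, then $\eta=p+O(p^{1/2})$ by Hasse's bound.
\end{proof}

\begin{lm}\label{sieve}
We have $M(z)\ll T^\epsilon(\Pi_7/P+\Pi_5)\ll T^\epsilon QY^2$.
\end{lm}

\begin{proof}
The second bound follows from $Y^8\ll D^{3/10}$, since
\[\Pi_7/P\asymp A^{\frac32}b^{-\frac12}Y^2\qquad\text{and}\qquad\Pi_5\asymp A^{\frac54}b^{\frac3{20}}c^{\frac7{12}}Y^{10}.\]
For the first, Lemma~\ref{multiplicity} allows us to count the $\ell\in\Lambda$ with $|\ell|\leq R$ that lie in $K_x$ for some $x\in\xx(\qq)$. There are $O(\Pi_7)$ of them in any case, so we may assume that $P>T^\epsilon$. Those with $F(\ell)=0$ number $O(T^\epsilon\Pi_5)$, by Lemmas~\ref{sides} and~\ref{growth}.

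Let $\mathcal P$ be the set of primes in $[P,2P]$ that are outside $S$ and do not divide $bc$. For such primes $\Lambda/p\Lambda=\Lambda^*/p\Lambda^*=V(\ff_p)$. If $\ell$ is one of the remaining sextics and $p\nmid F(\ell)$, then the fiber over $\ell$ is \'etale of degree $2$ over $\zz_p$ and has a rational point. Hence $r_p(\ell)=2$, and $\psi_p(\ell)\geq\frac12$. This holds for all but $O(\log T)$ of the primes in $\mathcal P$, and at the others $\psi_p(\ell)\geq-O(1)$.

Fix a Schwartz function $W_0\geq0$ on $V(\rr)$ that is at least $1$ on the unit ball and has compactly supported Fourier transform. Put $W(\ell)=W_0(g_z^{-1}\ell/R)$. The number of remaining sextics is then
\begin{equation}\label{square}
\ll\frac1{(\#\mathcal P)^2}\sum_{p,p'\in\mathcal P}\ \sum_{\ell\in\Lambda}W(\ell)\psi_p(\ell)\psi_{p'}(\ell).
\end{equation}

Consider first the terms with $p=p'$. By Lemmas~\ref{geometry}(2) and~\ref{fourier}, $\psi_p$ is $O(1)$ off a variety of dimension at most $4$, is $O(p)$ away from the origin, and is $O(p^3)$ at the origin. The vectors whose reductions lie on a variety of dimension $k$ and bounded degree have total weight
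\[\ll\prod_{i\leq k}(1+n_i)\prod_{i>k}(1+n_i/p),\]
by the Schwartz--Zippel bound and the decay of $W_0$. So these terms contribute to \eqref{square} at most
\[\ll\frac{T^\epsilon}P\Big(\Pi_7+P^2\max_{j\geq4}\frac{\Pi_j}{P^{j-4}}+P^6\max_{j\geq0}\frac{\Pi_j}{P^j}\Big)\ll T^\epsilon\Big(\frac{\Pi_7}P+\Pi_5\Big),\]
where we used $P\ll\nu_5$ and $\nu_7\gg1$.

For $p\neq p'$, Poisson summation shows that the inner sum in \eqref{square} is
\[\ll\frac{n_1\cdots n_7}{P^6}\cdot\#\{h\in\Lambda^*:\ |h|\ll P^2/R,\ \ pp'\mid G(h)\}.\]
This ball in $\Lambda^*$ has sides $\asymp P^2/n_7,\ldots,P^2/n_1$. We count the $h$ with $G(h)=0$ by Lemma~\ref{growth}. Any other $h$ occurs for only $O((\log T)^2)$ pairs $(p,p')$. By Lemma~\ref{sides}, the terms with $p\neq p'$ therefore contribute
\[\ll T^\epsilon\Big(\max_{2\leq j\leq7}P^{8-2j}\Pi_j+\max_{0\leq j\leq7}P^{6-2j}\Pi_j\Big),\]
and this is $O(T^\epsilon\Pi_7/P)$ by \eqref{Pbounds}.
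\end{proof}

It remains to combine the two cases and to account for twists.

\begin{proof}[Proof of Theorem~\ref{mainthm}]
We first count the $\pp\rho$ with $abc^2\leq X$. Duke and Kowalski \cite{DK} proved that there are $O(X^{1+\epsilon})$ elliptic curves over $\qq$ of conductor at most $X$. So $O(X^{31/20+\epsilon})$ of the $\pp\rho$ are exceptional.

For each of the others, choose between $X_\rho$ and $X'_\rho$ so that $a\geq b$. If $a\geq(bc)^2$, we keep this choice. If not, we make the other choice, after which $a\leq b\leq(ac)^2$. Let $A$ be the power of $2$ with $A/2<a\leq A$. In the first case we apply Lemmas~\ref{depth} and~\ref{sieve} on dyadic ranges of the depth, and in the second we apply Lemma~\ref{balanced}. In both cases, \eqref{average} gives
\[\#\big(\Gamma_0(bc)\backslash\mathcal S\big)\ll T^\epsilon\,bc\,Q\ll\frac{X^{\frac{31}{20}+\epsilon}}{bc}.\]
Summing over $A$, $b$, $c$ and the $O(X^\epsilon)$ choices of $(\delta_p)_{p\mid c}$, we find $O(X^{31/20+\epsilon})$ projective representations.

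Finally, let $n$ be the product of the primes outside $S$ at which $\rho$ is ramified and $\pp\rho$ is not. Inertia acts at these primes by $\pm1$, so the conductor of $\rho$ is at least $abc^2n^2$. Two representations with the same determinant and the same projectivization differ by a quadratic character, so $\pp\rho$ and $n$ leave $O(X^\epsilon)$ choices for $\rho$. Therefore
\[N(X)\ll X^\epsilon\sum_{n\geq1}\Big(\frac X{n^2}\Big)^{\frac{31}{20}}\ll X^{\frac{31}{20}+\epsilon}.\qedhere\]
\end{proof}

\end{document}
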